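\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,enumerate}
\title{Minimal surfaces of every genus bounded by one analytic Jordan curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\r{\mathbb{R}}
\def\c{\mathbb{C}}
\def\ri{{\rm i}}
\def\re{{\rm e}}
\def\eps{\varepsilon}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newenvironment{proof}{\trivlist
\item[\hskip\labelsep{\em Proof}\,:]}{\hfill{$\Box$}\endtrivlist}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}

\begin{document}
\maketitle

\section{Introduction and preliminaries}\label{sec:intro}

It is an old question whether a sufficiently regular Jordan curve in $\r^3$ can bound infinitely many compact minimal surfaces (see \cite{nitsche}). Finiteness is known under various restrictions. A real analytic curve bounds finitely many disks of least area (Tomi \cite{tomi}), and finitely many minimal disks if its total curvature is at most $6\pi$ (Beeson \cite{beeson}). A smooth curve bounds finitely many oriented surfaces of least area (Hardt and Simon \cite{hs}), and a generic one bounds finitely many minimal disks (B\"ohme and Tromba \cite{bt}). For total curvature less than $4\pi$, the genus is bounded in terms of the curve (Ekholm, White and Wienholtz \cite{eww}, Tinaglia \cite{tinaglia}).

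The known examples of non-finiteness with analytic boundary change the setting. Morgan found one in $\r^4$ \cite{morgan1}, and showed that four circles in $\r^3$ can bound minimal surfaces of arbitrarily high genus \cite{morgan2}. Pitts and Rubinstein \cite{pr} needed only three boundary components. Very recently, Bernstein and Ketover \cite{bk} proved that a great circle of $\mathbb{S}^3$ bounds embedded non-orientable minimal surfaces of unbounded genus. They present it as the first real analytic Jordan curve bounding embedded minimal surfaces of infinitely many topological types. As far as we know, no real analytic Jordan curve in $\r^3$ was known to bound infinitely many minimal surfaces, even immersed ones.

The purpose of this paper is to construct such a curve. Let $\rho$ denote the $180^\circ$ rotation about the $x_3$-axis.

\begin{theorem}\label{main}
There is a real analytic Jordan curve in $\r^3$ that bounds, for every $n\geq0$, a compact, connected, orientable, immersed minimal surface of genus $n$ without branch points. The curve is $\rho$-invariant, and every $\rho$-invariant curve in a $C^4$ neighborhood of it has the same property.
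\end{theorem}

So the finiteness question has a negative answer for analytic Jordan curves in $\r^3$ when the topological type is left free, and the failure persists under symmetric perturbations. We do not obtain embedded surfaces, and we say nothing about finiteness for a fixed genus.

Our use of Weierstrass data is in the spirit of the work of Ferrer and Mart\'{\i}n \cite{fm}. They deform a known minimal disk by translating one part of it relative to another, and they describe the result by a multivalued Gauss map with prescribed fractional exponents. They then close the periods by finding the signs of the period functions at degenerate configurations and making their zero sets cross. We start from a minimal disk with two sheets tangent to the $x_3$-axis, and we push these sheets across the axis by a small fixed amount. We show that this one displacement leaves room for any number of handles. There are now $4n$ real periods, and a Brouwer degree takes the place of the crossing of two curves. The main point is that the estimates do not depend on $n$.

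We borrow other ideas too. Chains of branch points at which the Gauss map has alternately a zero and a pole were used by Sato \cite{sato} and by Weber and Wolf \cite{ww}. Counting modulo $2$ surfaces whose handles are lined up along an axis of symmetry is due to Hoffman and White \cite{hw}. The geometric picture is that of the necks of Traizet \cite{traizet} and the Scherk towers of Kapouleas \cite{kapouleas}, although we use no gluing theorem. The chains in \cite{sato,ww} are real, thanks to vertical planes of symmetry. Our contour has no such planes, so our chains are complex and we must keep them from bending.

We identify $\r^3$ with $\c\times\r$. Given a meromorphic function $G$ and a holomorphic form $dh$ on a Riemann surface, the Weierstrass formula
\begin{equation}\label{weier}
X=(F,\,2\Re h),\qquad dF=\overline{G^{-1}dh}-G\,dh,
\end{equation}
defines a conformal minimal immersion if $F$ and $\Re h$ are single-valued and the metric $(|G|+|G|^{-1})|dh|$ is regular. We fix $\alpha\in\,]0,1[$ and write $A^{k,\alpha}$ for the holomorphic functions of class $C^{k,\alpha}$ up to the boundary.

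In Sect.~\ref{deter} we define the contour and a $4n$-parameter family of Weierstrass data adapted to it. In Sect.~\ref{examples} we solve the period problem, assuming six claims. These are proved in Sect.~\ref{details}.

\section{Determination of the Weierstrass representation}\label{deter}

Given a contour $\Gamma$, we look for a minimal immersion $X:M\to\r^3$ with the following properties:
\begin{enumerate}[{\sc {A}.1}]
\item $M$ is a two-sheeted covering of a closed disk with $2n+1$ branch points. Hence it is orientable, has genus $n$, and has one boundary component.
\item If $\iota$ is the deck transformation, then $X\circ\iota=\rho\circ X$.
\item $X$ maps $\partial M$ diffeomorphically onto $\Gamma$.
\end{enumerate}
An object on $M$ is called odd if $\iota$ changes its sign.

\subsection{The contour}

For small $d\geq0$ put
$$p_d(w)=(d-w^2)\sqrt{1+w},\qquad q_d(w)=\sqrt{1+w}\;p_d'(w)=\tfrac12(d-w^2)-2w(1+w),$$
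$$G_d(w)=\frac{\sqrt{q_d(w)^2+4(1+w)}-q_d(w)}{2\sqrt{1+w}} .$$
The radicand and the numerator are positive on $[-1,0]$. So $G_d=(1+w)^{-1/2}\re^{\phi_d}$, with $\phi_d$ holomorphic in a fixed neighborhood of $[-1,0]$ and real on the real axis. Note that $G_d^{-1}-G_d=p_d'$.

Let $\Omega$ be the interior of a thin ellipse with foci $-1$ and $0$, translated slightly in the imaginary direction so that it still contains $[-1,0]$. Let $\widetilde\Omega=\{\xi\in\c \mid \xi^2-1\in\overline\Omega\}$, a closed disk that covers $\overline\Omega$ twice by $w=\xi^2-1$. The data $(G_d,dw)$ define a minimal immersion $X_d=(F_d,2\Re w)$ of $\widetilde\Omega$, where $F_d$ is odd. Put $\Gamma_d=X_d(\partial\widetilde\Omega)$.

Near $w=0$, on the sheet that contains $\xi=1$, write $G_d=\re^{V_d}$. Then $\sinh V_d=-p_d'/2$, and (\ref{weier}) gives
\begin{equation}\label{Fd}
V_d(w)=w+O(|w|^2+d),\qquad \Re F_d=\Re p_d,\qquad \Im F_d=-2\Im\int_0^w\cosh V_d .
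\end{equation}
Thus $X_0$ is tangent to the axis at $w=0$, while for $d>0$ this sheet crosses the axis at $w=\pm\sqrt d$.

\begin{lemma}\label{contour}
If the ellipse is thin enough, then $X_0$ is strictly stable, and $\Gamma_d$ is a real analytic Jordan curve for all small $d$.
\end{lemma}
\begin{proof}
The disk $\widetilde\Omega$ shrinks to the segment $[-1,1]$, so its first Dirichlet eigenvalue tends to infinity. This gives strict stability.

On that segment $X_0(\xi)=(-\xi(\xi^2-1)^2,\,2\xi^2-2)$, which is injective except that $X_0(1)=X_0(-1)$. So a double point of $X_0$ comes from two points $w,w'$ near $0$, on opposite sheets, with $\Re w=\Re w'$ and $F_0(w)=-F_0(w')$. By (\ref{Fd}) this forces $w'=\overline w$ and $\Re p_0(w)=0$. Since the ellipse has been translated, $w$ and $\overline w$ can both lie on $\partial\Omega$ only if $w$ is real. In that case $w\neq0$ and $p_0(w)\neq0$. Hence $\Gamma_0$ is embedded, and so is $\Gamma_d$ for small $d$.
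\end{proof}

We fix such an $\Omega$, and $r>0$ with $-1\notin\{|w|\leq 2r\}\subset\Omega$.

\subsection{The boundary condition}

The normal $N$ and the conormal $\nu$ of $X_0$ form a $\rho$-invariant normal frame along $\Gamma_0$. In a tubular neighborhood of $\Gamma_0$, let $\varpi(x)$ be the nearest point of $\Gamma_0$, and let $\Pi(x)\in\r^2$ be the coordinates of $x-\varpi(x)$ in this frame. A $\rho$-invariant curve that is $C^4$-close to $\Gamma_0$ has the form $\Gamma(\theta)=\{\Pi=\theta\circ\varpi\}$, for a small $\rho$-invariant $\theta\in C^4(\Gamma_0,\r^2)$. We write $\Gamma_d=\Gamma(\theta_d)$.

From now on $\zeta$ is the coordinate of $\Omega$, and $w=h(\zeta)$. Take $h\in A^{2,\alpha}(\Omega)$ near the identity, $\phi\in A^{1,\alpha}(\Omega)$, and a bounded holomorphic function $\psi$ on $\{|w|>r/2\}$. Consider the data
\begin{equation}\label{data}
dh=h'(\zeta)\,d\zeta,\qquad G=(1+\zeta)^{-1/2}\exp\big(\phi(\zeta)+\psi(h(\zeta))\big).
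\end{equation}
On the circle $\partial\widetilde\Omega$ the form $dF$ is odd, so it has a unique odd primitive. With this primitive, (\ref{weier}) defines a map $X^\partial\in C^{2,\alpha}(\partial\widetilde\Omega,\r^3)$.

\begin{lemma}\label{match}
For $d$, $\|\psi\|_\infty$ and $\|\theta-\theta_d\|_{C^4}$ small, there are $h$ and $\phi$, depending continuously on $(\psi,\theta)$, such that $X^\partial$ is a diffeomorphism onto $\Gamma(\theta)$ and
$$\|h-{\rm id}\|_{C^{2,\alpha}}+\|\phi-\phi_d\|_{C^{1,\alpha}}\leq C\big(\|\psi\|_\infty+\|\theta-\theta_d\|_{C^4}\big).$$
\end{lemma}
\begin{proof}
The expression ${\cal B}=\Pi(X^\partial)-\theta(\varpi(X^\partial))$ is a $C^1$ function of $(h,\phi,\psi,\theta)$, with values in the $\iota$-invariant elements of $C^{2,\alpha}(\partial\widetilde\Omega,\r^2)$. We construct a bounded right inverse of its derivative with respect to $(h,\phi)$ at $({\rm id},\phi_0,0,0)$.

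Let $(f_1,f_2)$ be given. By strict stability there is a unique Jacobi field $u$ on $\widetilde\Omega$ with boundary values $f_1$. For a tangent field $Z$, the variation $\dot X=uN+dX_0(Z)$ preserves conformality to first order if and only if $Z$ satisfies an equation $\overline\partial Z=cu$, where $c$ is smooth and depends only on $X_0$. We solve it with $\langle dX_0(Z),\nu\rangle=f_2$ on the boundary. This is possible, with a $C^{2,\alpha}$ estimate: on the unit disk, with coordinate $\omega$, one subtracts a Cauchy transform and then prescribes $\Re(Z/\omega)$ by a Schwarz integral. After averaging we may assume $\dot X\circ\iota=\rho\circ\dot X$.

Since $\dot X$ preserves conformality and minimality to first order, it is harmonic. Hence $\dot X=(\overline A-B,\,2\Re\dot h)$, with $A,B$ holomorphic and odd, and $\dot h$ holomorphic and even; we normalize $\Im\dot h(-1)=0$. Linearized conformality reads $G_0\,dA+G_0^{-1}dB=2\,d\dot h$. The form $G_0\,d\zeta$ is odd and has no zeros on $\widetilde\Omega$, so
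$$\dot\phi=\frac{dB}{G_0\,d\zeta}-\dot h'$$
belongs to $A^{1,\alpha}(\Omega)$. The variation $(\dot h,\dot\phi)$ changes $G\,dh$ by $dB$ and $G^{-1}dh$ by $dA$. Therefore it changes $\cal B$ by $(f_1,f_2)$.

Now apply the implicit function theorem to ${\cal B}=0$, with $(h-{\rm id},\phi-\phi_d)$ in the range of this right inverse and with parameters $(\psi,\theta,d)$. The solution is $C^1$ and vanishes when $\psi=0$ and $\theta=\theta_d$, which gives the estimate. Finally, $X^\partial$ takes values in $\Gamma(\theta)$ and is $C^1$-close to $X_0$, so it is a diffeomorphism onto $\Gamma(\theta)$.
\end{proof}

\subsection{The underlying complex structure and the Gauss map}\label{chains}

We choose a small $\eps>0$, and then $S\in\,]0,\eps^3]$ small in terms of $\eps$ and $\Omega$. We set
$$d=S^2/100,\qquad \Gamma=\Gamma(\theta),\qquad \delta:=\|\theta-\theta_d\|_{C^4}\leq d^2 .$$
{\em None of these choices depends on $n$.} The constants $C$, $c$ and those in $O(\cdot)$ depend only on $\Omega$, $r$ and $\alpha$, unless we say otherwise.

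Fix $n\geq1$. A {\em chain} is a point $z=(z_1,\dots,z_{2n})\in\c^{2n}$ with
$$|z_k|\leq S,\qquad \Delta_k:=z_{k+1}-z_k=\ell_k\re^{\ri\beta_k},\qquad \ell_k>0,\qquad|\beta_k|\leq\eps .$$
Let $\cal D$ be the open set where all these inequalities are strict. The segment $[z_k,z_{k+1}]$ is the $k$-th {\em link}. We call it a {\em slit} if $k$ is odd and a {\em gap} if $k$ is even. Let $m\leq3S$ be the total length of the slits, and put
\begin{equation}\label{psi}
\psi_z(w)=\frac12\int_{\rm slits}\frac{d\eta}{\eta-w},\qquad\mbox{so that}\qquad \re^{\psi_z(w)}=\prod_{j=1}^n\Big(\frac{w-z_{2j}}{w-z_{2j-1}}\Big)^{1/2}.
\end{equation}
All links are oriented from left to right. We have $|\psi_z|\leq Cm$ on $\{|w|>r/2\}$.

For $\lambda\in[0,1]$, let $(h,\phi)$ be given by Lemma \ref{match} for the pair $(\lambda\psi_z,\ \theta_d+\lambda(\theta-\theta_d))$. Define $G$ by (\ref{data}) with $\psi=\psi_z$. The map $h$ is injective, because it is $C^1$-close to the identity on a convex domain. The function $G$ is single-valued on the double covering $M$ of $\overline\Omega$ branched at $-1$ and at the points $h^{-1}(z_k)$. On $\{|w|\leq r\}$ we have
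\begin{equation}\label{V}
G=\re^{V(w)+\psi_z(w)},\qquad \|V-V_d\|_{C^1}\leq C(m+\delta),\qquad |V'-1|\leq\eps\ \mbox{ on }\{|w|\leq S\}.
\end{equation}
For $\lambda=0$ we simply have $h={\rm id}$ and $V=V_d$.

Let $F(z_1)$ be the integral of $dF$ along the following path: from $\zeta=-1$ straight to $h^{-1}(-r)$, and then, in the $w$-plane, straight to $z_1-3r/4$ and horizontally to $z_1$. On the $k$-th link put
$$P_k=\int G\,dw,\qquad P_k^*=\int G^{-1}dw,\qquad \Lambda_k=\log\big(P_k/\,\overline{P_k^*}\big).$$
The quotient does not depend on the branch of $G$, and the logarithm is specified in (\ref{Lambda}) below. We obtain a map, continuous in $(\lambda,z)$,
$$\Psi_\lambda(z)=\big(F(z_1),\Lambda_1,\dots,\Lambda_{2n-1}\big)\in\c^{2n}.$$

\begin{lemma}\label{close}
If $\Psi_1(z)=0$, the data (\ref{data}) define a minimal immersion of $M$ that satisfies {\sc A.1}--{\sc A.3}.
\end{lemma}
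\begin{proof}
At each branch point $dh$ has a simple zero and $G$ has a simple zero or pole. Neither has any other zero or pole, so the metric is regular. The integral of $dF$ on the $k$-th link is $\overline{P_k^*}-P_k=0$. Thus $dF$ has integral zero on each of $2n$ arcs that join the branch points successively. The lifts of these arcs generate $H_1(M,\mathbb{Z})$ and $dF$ is odd, so $F$ is single-valued. We normalize it to be odd. Then $X=X^\partial$ on $\partial M$, and Lemma \ref{match} gives {\sc A.3}.
\end{proof}

\section{The examples of arbitrary genus}\label{examples}

Lemma \ref{match} with $\psi=0$ gives a minimal disk bounded by $\Gamma$. By Lemmas \ref{contour} and \ref{close}, Theorem \ref{main} is then a consequence of the next result, with $\Gamma_d$ as the analytic curve.

\begin{theorem}\label{periods}
For every $n\geq1$, the map $\Psi_1$ has a zero in $\cal D$.
\end{theorem}

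We give the argument here and postpone the estimates to Sect.~\ref{details}. The first three claims concern the chains with $\Psi_\lambda(z)=0$ for some $\lambda\in[0,1]$.
\begin{enumerate}[{\sc {Claim} P.1}]
\item Such a chain has $|\beta_k|<\eps$ for all $k$.
\item Such a chain has $|z_k|<S$ for all $k$.
\item For fixed $n$, the lengths $\ell_k$ of such chains are bounded away from zero.
\end{enumerate}
They show that the set of zeros is compact in $[0,1]\times{\cal D}$. Hence the Brouwer degree of $\Psi_\lambda$ at $0$ is defined and does not depend on $\lambda$.

The map $\Psi_0$ commutes with complex conjugation. It follows that its degree is congruent modulo $2$ to the degree of its restriction to
$${\cal D}\cap\r^{2n}=\{-S<z_1<\dots<z_{2n}<S\}.$$
We recall why. Approximate $\Psi_0$ by a smooth map that commutes with conjugation. Adding a small real vector, and then a small real multiple of $\ri\Im z$, we make its real zeros nondegenerate, both for the restriction and for the full map. The other zeros come in conjugate pairs, and can be made nondegenerate in pairs.

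So let $\lambda=0$ and let the chain be real. Then $F(z_1)$ is real and
$$\Lambda_k=\log\int_{z_k}^{z_{k+1}}|G|\,dw-\log\int_{z_k}^{z_{k+1}}|G|^{-1}dw .$$
For $1<k<2n$, let $E_k$ be the value of $\Lambda$ on the gap that has $z_k$ as an endpoint, minus its value on the slit that has $z_k$ as an endpoint. Put $E_1=E_{2n}=0$. After an invertible linear change in the target, our map becomes $(F(z_1),\Lambda_1,E)$, where $E=(E_2,\dots,E_{2n-1})$. The equation $E=0$ says that all the $\Lambda_k$ are equal.

When chains converge to a point of $\c^{2n}$, a {\em cluster} is a maximal group $z_i,\dots,z_j$, with $i<j$, of vertices that have the same limit. For real chains and $\lambda=0$ we have:
\begin{enumerate}[{\sc {Claim} R.1}]
\item $\Lambda_1\geq2V_d(z_1)$ and $\Lambda_{2n-1}\leq2V_d(z_{2n})$.
\item If all the $\Lambda_k$ vanish, and $z_1=-S$ or $z_{2n}=S$, then $F(z_1)<0$. If the whole chain shrinks to a point $x$, then $F(z_1)\to p_d(x)$.
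\item If $z_i,\dots,z_j$ is a cluster other than the whole chain, then $\liminf(E_j-E_i)>0$.
\end{enumerate}
We now make three linear homotopies, and check that the zeros stay in a compact subset of ${\cal D}\cap\r^{2n}$. In the first two the equation $E=0$ is kept, so {\sc Claim R.3} excludes all clusters except the whole chain.

First, replace $F(z_1)$ by $S/2-(z_{2n}-z_1)$. At a zero of this homotopy all the $\Lambda_k$ vanish. By {\sc Claim R.1} we have $z_1\leq w_d\leq z_{2n}$, where $w_d=O(d)$ is the zero of the increasing function $V_d$. If $z_1=-S$ or $z_{2n}=S$, both functions are negative, by {\sc Claim R.2}. If the chain shrinks to a point, that point is $w_d$. Then both functions have positive limits, since $p_d(w_d)=d+O(d^2)$.

Second, replace $\Lambda_1$ by $z_1+z_{2n}$. Now $z_{2n}-z_1=S/2$ at a zero. If $z_1=-S$, then $\Lambda_1=\Lambda_{2n-1}\leq2V_d(-S/2)<0$, and both functions are negative. If $z_{2n}=S$, both are positive in the same way.

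Third, replace each $E_k$ by $z_k^*-z_k$, where the points $z_k^*$ are equally spaced from $z_1^*=z_1$ to $z_{2n}^*=z_{2n}$. At a zero we have $z_1=-S/4$ and $z_{2n}=S/4$. The new functions also satisfy the inequality of {\sc Claim R.3}, so no cluster can form.

The final map is affine and has exactly one zero. Its degree is $\pm1$. Therefore the degree of $\Psi_1$ is odd, and Theorem \ref{periods} is proved.

\begin{remark}
The branch points of $M$ are mapped to the $x_3$-axis. By the proof of {\sc Claim P.2}, the $2n$ points that produce the handles lie in a segment of length $O(\sqrt d)$, whatever the value of $n$.
\end{remark}

\begin{remark}
The curves in Theorem \ref{main} include some that are parametrized by trigonometric polynomials. Indeed, it suffices to truncate the Fourier series of an equivariant analytic parametrization of $\Gamma_d$.
\end{remark}

\section{Appendix: Technical estimates}\label{details}

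We begin with the behavior of $G$ along a link. We extend the chain by two horizontal rays, one to the left of $z_1$ and one to the right of $z_{2n}$. Every chord of the extended curve makes an angle of at most $\eps$ with the horizontal. For $s\in\,]0,1[$ write
$$f(s)=(-1)^k\log G(z_k+s\Delta_k)=u(s)+\ri v(s),\qquad L(s)=\log\frac{s}{1-s}.$$
Note that $L'=1/s+1/(1-s)$.

\begin{lemma}\label{link}
There is $\gamma=\frac12+O(\eps^2)$ such that, on every link of every chain,
\begin{enumerate}[a)]
\item $\ell_k/2\leq u'\leq\gamma L'$ and $|v'|\leq6\eps u'$,
\item if $\beta_k=\pm\eps$, then $\pm v'\geq-(\eps/3+C\eps^2)L'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $w=z_k+s\Delta_k$. By (\ref{psi}) and (\ref{V}),
\begin{equation}\label{fprime}
f'(s)=(-1)^k\Delta_kV'(w)+\frac{\Delta_k}2\int_{\cal E}\frac{d\eta}{(\eta-w)^2}.
\end{equation}
Here $\cal E$ is the union of the slits if $k$ is even, and the union of the gaps and the two rays if $k$ is odd. The argument of $\Delta_k\,d\eta/(\eta-w)^2$ lies in $[-4\eps,4\eps]$. If $k$ is even, the same is true of the first term of (\ref{fprime}), whose real part is at least $\ell_k/2$. If $k$ is odd, the rays contribute at least $\ell_k/(5S)$ to the real part of the second term, while the first term has modulus at most $2\ell_k$. This gives $u'\geq\ell_k/2$ and $|v'|\leq6\eps u'$.

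The second term of (\ref{fprime}) is unchanged by similarities, so we may compute it with the link moved to $[0,1]$. The rest of the curve is then a graph of slope at most $\mu=\tan2\eps$. So that term has modulus at most $L'/(2\cos2\eps)$. Since $\ell_k\leq2\eps^3$, part \emph{a)} follows.

For \emph{b)} assume $\beta_k=\eps$; the other case is symmetric. In the same normalization, all the other pieces of the curve have slope in $[-\mu,0]$. The part to the left of the link is $\eta=s-x+\ri\mu K(x)$ with $x\geq s$, where $K(s)=0$ and $0\leq K'\leq1$. Its contribution to $v'$ is
$$-\frac12\int_J\Big(\frac{\mu K}{x^2+\mu^2K^2}\Big)'dx=-\frac\mu2\int_J\Big(\frac{K'}{x^2}-\frac{2K}{x^3}\Big)dx+O(\eps^3/s),$$
where $J\subset[s,\infty[$ corresponds to $\cal E$. Define $H$ by $H(s)=0$ and $H'=K'\mathbf 1_J$. Then $0\leq H\leq K$ and $H'\leq\mathbf 1_J$. Integrating by parts,
$$\int_J\Big(\frac{K'}{x^2}-\frac{2K}{x^3}\Big)dx\leq\int_s^\infty H'\Big(\frac1{x^2}-\frac{2H}{x^3}\Big)dx=\int_s^\infty\Big(\frac{2H}x-\frac{3H^2}{x^2}\Big)\frac{dx}{x^2}\leq\frac1{3s},$$
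because $2y-3y^2\leq1/3$. The part to the right is $\eta=s+x-\ri\mu K(x)$ with $x\geq1-s$, and gives the same bound with $1-s$ in place of $s$. Hence $v'\geq-(\mu/6+C\eps^3)L'$.
\end{proof}

By \emph{a)} we have $|u-u(\frac12)|\leq\gamma|L|$ and $|v-v(\frac12)|\leq6\eps\gamma|L|$. Also $L^2\re^{\gamma|L|}$ is integrable. Let $\langle\cdot\rangle_\pm$ denote the mean with respect to the measure $\re^{\pm u}ds$, and put $I_\pm=\int_0^1\re^{\pm(f-f(1/2))}ds$. Then
\begin{equation}\label{Ipm}
c\leq|I_\pm|=(1+O(\eps^2))\int_0^1\re^{\pm(u-u(1/2))}ds\leq C,\qquad
\arg I_\pm=\pm\langle v-v(\tfrac12)\rangle_\pm+O(\eps^2).
\end{equation}
In particular the arguments are $O(\eps)$. We choose the logarithm in the definition of $\Lambda_k$ so that
\begin{equation}\label{Lambda}
\Re\Lambda_k=(-1)^k\Big(2u(\tfrac12)+\log\frac{|I_+|}{|I_-|}\Big),\qquad \Im\Lambda_k=2\beta_k+\arg I_++\arg I_- .
\end{equation}
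Thus $\Re\Lambda_k$ differs by a bounded amount from the value of $2\log|G|$ at the midpoint of the link.

\begin{lemma}\label{sign}
Let $f=u+\ri v$ satisfy $0<u'\leq\gamma L'$ and $|v'|\leq6\eps u'$ on $]0,1[$, and suppose that $u(0^+)=0$. Then $\big|\int_0^1\re^f\big|\geq1>\big|\int_0^1\re^{-f}\big|$.
\end{lemma}
\begin{proof}
The second inequality is clear. If $u(\frac12)\geq1$, then (\ref{Ipm}) gives $|\int\re^f|\geq(1-C\eps^2)(1+\re)/2>1$.

Suppose $u(\frac12)<1$. We may assume $v(0^+)=0$, so that $|v|\leq6\eps u$. Let $\tau>\frac12$ be the point where $u=1$, or $\tau=1$ if there is none. On $]0,\tau[$ we have $\Re\re^f\geq\re^u\cos(6\eps u)\geq1$. On $]\tau,1[$ we have $1\leq u\leq1+\gamma\log\frac{2(1-\tau)}{1-s}$, and so
$$\Re\int_\tau^1\re^f\geq\int_\tau^1\re^u(1-18\eps^2u^2)\geq(\re-C\eps^2)(1-\tau)\geq1-\tau .$$
Adding the two contributions gives $\Re\int_0^1\re^f\geq1$.
\end{proof}

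Next we study the two ends of the chain.

\begin{lemma}\label{ends}
Let $a=z_1$. There are a real number $I$ with $0\leq I\leq Cm\log(1/m)$ and a complex number $\kappa$ with $|\kappa-2|\leq\frac12$ such that
$$F(z_1)=F_d(a)-\kappa I+O(\delta).$$
If all the $\Lambda_k$ vanish, the same holds with $a=z_{2n}$. For $\lambda=0$ the term $O(\delta)$ is absent.
\end{lemma}
\begin{proof}
By Lemma \ref{match}, $F-F_d=O(m+\delta)$ at $a-3r/4$. On the segment $w=a-x$, $0<x\leq3r/4$, formula (\ref{psi}) gives $|\arg\psi_z|\leq2\eps$ and
$$\frac m{3(x+2S)}\leq\Re\psi_z\leq|\psi_z|\leq\frac35\log\Big(1+\frac mx\Big).$$
Put $I=\int_0^{3r/4}\Re\psi_z\,dx$. Then $c\,m\log(1/S)\leq I\leq Cm\log(1/m)$. On this segment $dw$ is real, and by (\ref{V})
$$\frac{d(F-F_d)}{dw}=-2\Re\psi_z+O\big(m+\delta+(x+S)|\psi_z|+\re^{|\psi_z|}-1-|\psi_z|\big).$$
The integral of the error term is $O(m+\delta+SI)$. For small $S$, the part $O(m+SI)$ has modulus at most $I/2$. This proves the first assertion.

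If all the $\Lambda_k$ vanish, $F$ takes the same value at $z_1$ and $z_{2n}$. We can compute the latter by going around the chain through the upper half of the annulus $r/2<|w|\leq r$, as far as $z_{2n}+3r/4$, and then horizontally to $z_{2n}$. On this last segment both $\Re\psi_z$ and the direction of integration are reversed. The same computation applies, with $I=\int|\Re\psi_z|\,dx$.
\end{proof}

\noindent{\sc Proof of claim P.1.} Suppose $\beta_k=\eps$. Since $u$ is increasing, $\langle g\rangle_+\geq\langle g\rangle_-$ for every nondecreasing $g$. We apply this to $g=v+(\eps/3+C\eps^2)L$, using Lemma \ref{link}\,\emph{b)}. With (\ref{Ipm}) and (\ref{Lambda}) we obtain
$$\Im\Lambda_k\geq2\eps-(\eps/3+C\eps^2)\big(\langle L\rangle_+-\langle L\rangle_-\big)-C\eps^2 .$$
As $\gamma L-u$ is nondecreasing, replacing the weight $\re^u$ by $\re^{\gamma L}$ can only increase the mean of $L$. Hence
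$$\langle L\rangle_+\leq\frac{\int_0^1L\,s^\gamma(1-s)^{-\gamma}ds}{\int_0^1s^\gamma(1-s)^{-\gamma}ds}=2+O(\eps^2).$$
Indeed, the quotient is the difference of the values of the digamma function at $1+\gamma$ and $1-\gamma$, which equals $2$ for $\gamma=\frac12$. In the same way $\langle L\rangle_-\geq-2-C\eps^2$. Therefore $\Im\Lambda_k\geq\frac23\eps-C\eps^2>0$. Symmetrically, $\beta_k=-\eps$ gives $\Im\Lambda_k<0$.

\medskip
\noindent{\sc Proof of claim P.2.} Let $a$ be $z_1$ or $z_{2n}$. Lemma \ref{ends} gives $F_d(a)=\kappa I+O(\delta)$, so $|\Im F_d(a)|\leq\Re F_d(a)+C\delta$. By (\ref{Fd}),
$$|\Im a|\leq2d-(\Re a)^2+(\Im a)^2+C|a|^3 .$$
Since $|a|\leq S$ is small, this implies $|a|^2\leq2d+C|a|^3$, and so $|a|\leq2\sqrt d$. Every vertex is within $|z_{2n}-z_1|/\cos\eps$ of $z_1$. Hence $|z_k|\leq7\sqrt d<S$.

\medskip
\noindent{\sc Proof of claim P.3.} In this proof the constants may depend on $n$. Take a convergent sequence of zeros $(\lambda,z)$ for which some $\ell_k$ tends to $0$. The functions $V$ converge, and $G$ converges to a function $G_\infty$ away from the limits of the vertices. Consider a cluster, with limit $a$ and diameter $\sigma\to0$.

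Suppose it has an odd number of vertices. The midpoint of its longest link is at distance between $c\sigma$ and $\sigma$ from all of them. So $|G|$ is comparable to $\sigma^{\pm1/2}$ at this midpoint. This contradicts $\Re\Lambda_k=0$, by (\ref{Lambda}).

Thus every cluster has an even number of vertices, and $G_\infty$ is regular and nonzero at $a$. We show that
\begin{equation}\label{one}
|G_\infty(a)|=1 .
\end{equation}
Let $b$ be the sum of the $\Delta_k$ over the first, third, \dots\ links of the cluster. Its modulus is comparable to the total length of these links. On a small fixed circle about $a$ we have
$$G=Q(w)\Big(1\mp\frac b{2(w-a)}+o(|b|)\Big),$$
where $Q$ is holomorphic, has no zeros in the closed disk, and converges to $G_\infty$. So on this circle
$$\oint G\,dw=\mp\pi\ri\, b\,G_\infty(a)+o(|b|),\qquad \oint G^{-1}dw=\pm\pi\ri\, b/G_\infty(a)+o(|b|).$$
The circle is homologous to the sum of the loops around those links, and $P_k=\overline{P_k^*}$ on each of them. Hence the two integrals are conjugate. Comparing their moduli gives (\ref{one}).

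Suppose the cluster is not the whole chain. Then some link whose length does not tend to zero has $a$ as an endpoint in the limit. Lemma \ref{link}\,\emph{a)} passes to the limit on this link. So does the equality $|\int\re^f|=|\int\re^{-f}|$, by dominated convergence. Replacing $f(s)$ by $-f(1-s)$ if necessary, we get $u(0^+)=0$ from (\ref{one}). This contradicts Lemma \ref{sign}.

Finally, suppose the whole chain shrinks to $a$, so that $m\to0$. Lemma \ref{ends} gives $F_d(a)=O(\delta)$. By (\ref{V}) and (\ref{one}), $\Re V_d(a)=O(\delta)$. Here the constants do not depend on $n$. From (\ref{Fd}) we get first $\Im a=O(\delta)$, then $a=O(d)$, and then $\Re F_d(a)=d+O(d^2)$. This is incompatible with $F_d(a)=O(\delta)$, because $\delta\leq d^2$ and $d$ is small.

\medskip
\noindent{\sc Proof of claim R.1.} We use two elementary facts about a real link $[a,b]$ and the factor $T(w)=|(w-b)/(w-a)|^{1/2}$.
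\begin{enumerate}[(i)]
\item $T>1$ to the left of the link and $T<1$ to its right.
\item $\int_a^bT=\int_a^bT^{-1}$. So if $|G|=Q\,T^{\pm1}$ on the link, its value of $\Lambda$ lies between $2\log\inf Q$ and $2\log\sup Q$.
\end{enumerate}
On the first slit, $Q$ is the product of $\re^{V_d}$ and the factors $T$ of slits lying to the right. Thus $Q\geq\re^{V_d(z_1)}$. On the last slit, $Q\leq\re^{V_d(z_{2n})}$ in the same way.

\medskip
\noindent{\sc Proof of claim R.2.} Both assertions follow from Lemma \ref{ends}, since $F_d=p_d$ on the real axis and $p_d(\pm S)<0$.

\medskip
\noindent{\sc Proof of claim R.3.} We may assume that the chains converge. Let $a$ be the limit of the cluster. The {\em outer links} are the link ending at $z_i$, if $i>1$, and the link starting at $z_j$, if $j<2n$. At least one of them exists. Their lengths do not tend to zero, so their values of $\Lambda$ have finite limits.

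Suppose first that the cluster has an even number of vertices, and put $g=2\log|G_\infty(a)|$. Assume that its first and last links are slits, so that the outer links are gaps. Facts (i) and (ii), applied to the slits of the cluster, give $\liminf\Lambda_i\geq g\geq\limsup\Lambda_{j-1}$. By Lemma \ref{link}, $|G_\infty|$ is strictly increasing on the outer links. Hence $\lim\Lambda_{i-1}<g<\lim\Lambda_j$, for those that exist. It follows that $\limsup E_i<0$ if $i>1$, and $\liminf E_j>0$ if $j<2n$.

If instead the first and last links are gaps, we group the vertices of the cluster by gaps, each of which contributes a factor $T^{-1}$. All the inequalities for the $\Lambda_k$ are reversed. So are the roles of the inner and outer links in the definition of $E_i$ and $E_j$, and the conclusion is the same.

Suppose now that the cluster has an odd number of vertices, and that $i$ and $j$ are odd. Then $G$ has poles at $z_i$ and $z_j$. On the first link of the cluster we group $z_i,\dots,z_{j-1}$ by slits. By (i), $Q\geq c|w-z_j|^{-1/2}$ there, so $\Lambda_i\to+\infty$. On the last link we group $z_{i+1},\dots,z_j$ by gaps. We get $Q\geq c|w-z_i|^{-1/2}$, so $\Lambda_{j-1}\to+\infty$. The first link is a slit and the last is a gap. Therefore $E_j\to+\infty$, and $E_i\to-\infty$ unless $i=1$.

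If $i$ and $j$ are even, the same argument applied to $G^{-1}$ gives $\Lambda_i\to-\infty$ and $\Lambda_{j-1}\to-\infty$. Now the first link is a gap and the last is a slit. So $E_i\to-\infty$, and $E_j\to+\infty$ unless $j=2n$. As $E_1=E_{2n}=0$, the claim holds in all cases.

\end{document}
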